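\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}

\begin{document}
\title[Free absorption from partial conjugate variables]{Free absorption from partial conjugate variables, with applications to $q$-semicircular families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a II$_1$ factor $M$ is isomorphic to $M*L(\F_\infty)$ whenever it has a non-inner analytic derivation into its coarse bimodule, with an analytic partial conjugate variable and a non-amenability set in its domain. Such derivations characterize the free products of diffuse algebras, which gives an analogue of Stallings' theorem for II$_1$ factors. As an application, for every $q\in(-1,1)$ and every finite $n\ge2$, the factor $M_q$ generated by $n$ $q$-semicircular variables satisfies $M_q\cong M_q*L(\F_\infty)$. The same holds for every bounded solution, in at least two variables, of the Schwinger--Dyson equations of a polynomial potential.
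\end{abstract}
\maketitle

\section{Introduction.}

The $q$-semicircular variables $X_1,\dots,X_n$ of Bo\.zejko and Speicher \cite{BS} depend on a parameter $q\in(-1,1)$, and are freely independent when $q=0$. In \cite{Sh1}, Shlyakhtenko asked whether the algebra $M_q$ that they generate is still of ``free'' type when $q\ne0$. For small $q$ he proved that it is solid, and that the non-microstates free entropy dimension $\delta^*$ of its generators exceeds $1$. His estimate for $\delta^*$ rests on partial conjugate variables, which are attached to derivations with values in $L^2(M_q)\otimes L^2(M_q)$.

Much more is known today. For $2\le n<\infty$ and all $q$, the algebra $M_q$ is a factor \cite{Ri}, it is strongly solid \cite{Av}, and its generators have finite free Fisher information \cite{MS}. Guionnet and Shlyakhtenko \cite{GS} showed that $M_q$ is a free group factor when $|q|$ is small in terms of $n$, while Caspers \cite{Ca} showed that it is not when $n=\infty$ and $q\neq0$. The case of finite $n$ and large $|q|$ is listed as open in \cite{AJW}. In that range, the results just quoted show that $M_q$ shares various properties with free products. They do not exhibit a free decomposition.

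We construct one. We prove that
\[
M_q\cong M_q*L(\F_\infty)\qquad\text{for all }-1<q<1\text{ and }2\le n<\infty .
\]
This follows from a general result, Theorem \ref{thm:main}. If a II$_1$ factor $M$ has a non-inner derivation which, together with its partial conjugate variable, is given by convergent power series in generators that contain a non-amenability set, then $M\cong M*L(\F_\infty)$. No smallness or convexity is required. Thus the derivations used in \cite{Sh1} to prove $\delta^*>1$, when they are analytic, split the algebra.

The converse is also true, and we obtain a characterization of free products in terms of derivations (Theorem \ref{thm:stallings}). Dabrowski and Ioana \cite{DI} proved that factors with unbounded algebraic derivations have no Cartan subalgebras, and remarked that they knew no example which was not essentially a free product. Our theorem shows that every such factor is a free product.

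The closest earlier work is OpenAI's proof that the free group factors are isomorphic \cite{OAI}, and Shlyakhtenko's subsequent isomorphism and absorption theorems for semicircular and reduced free group $C^*$-algebras \cite{Sh3}. The overall strategy here comes from \cite{OAI}: a trace-preserving flow which hardly moves the generators can change a long word in them by a new free generator, and this can be iterated. Those papers start from an algebra which is given as a free product. Without that structure we need two other ingredients. The first is that long random products of unitaries are approximate eigenvectors of the Laplacian of the derivation. This allows a small part of a free semicircular variable to be rotated into $M$. The second is a scheme of repeated weak interactions, which moves all of that variable into $M$. We do not use the results of \cite{OAI} or \cite{Sh3}, and the case $q=0$ gives another proof that $L(\F_n)\cong L(\F_\infty)$.

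\section{Derivations and Free Absorption.}

\subsection{Analytic derivations.}

Let $(M,\tau)$ be a tracial von Neumann algebra generated by a finite or countable family $X=(X_i)_{i\in I}$ of self-adjoint elements with bounded norms. We rescale so that $\sup_i\|X_i\|=2$. Inner products are $\langle x,y\rangle=\tau(y^*x)$, and all automorphisms preserve the trace.

Let $\cM=M\bar\otimes M^{op}$, with trace $\tau_2=\tau\otimes\tau$ and product $(a\otimes b)\#(c\otimes d)=ac\otimes db$. We also write $(a\otimes b)\#z=azb$. The space $L^2(\cM)$ is the coarse bimodule, with $x\zeta y=(x\otimes y)\#\zeta$. The formula $(a\otimes b)^\dagger=b^*\otimes a^*$ defines a conjugate-linear $*$-automorphism of $\cM$. As in \cite{DI}, a finite set $F\subset M$ is a \emph{non-amenability set} if there is a constant $C$ with
\[
\|\zeta\|_2\le C\sum_{x\in F}\|x\zeta-\zeta x\|_2,\qquad\zeta\in L^2(\cM).
\]

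For a power series $f=\sum_m f_m\,m$ in noncommuting indeterminates $t_i$, put $\|f\|_r=\sum_m|f_m|r^{\deg m}$. Define the same norm for double series $\sum f_{m,m'}\,m\otimes m'$, using the total degree. Let $\cA\subset M$ and $\cA_2\subset\cM$ consist of the values at $X$ of the series, respectively the double series, whose norm is finite for some $r>2$. These are $*$-algebras. If $d$ is a derivation with values in series or double series, and $\|d(t_i)\|_R\le K$ for all $i$, then
\begin{equation}\label{eq:cauchy}
\|df\|_r\le\frac{K}{r'-r}\|f\|_{r'},\qquad 2<r<r'\le R,
\end{equation}
because $k\,r^{k-1}(r'-r)\le (r')^k$.

\begin{defn}
Let $\eta=(\eta_i)$ be double series with $\sup_i\|\eta_i\|_R<\infty$ for some $R>2$, and let $\delta=\partial^\eta$ be the derivation with $\delta(t_i)=\eta_i$. We call $\delta$ an \emph{analytic derivation} if there is $J\in\cA$ such that
\begin{equation}\label{eq:conj}
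\tau(Jf(X))=\tau_2((\delta f)(X))
\end{equation}
for all polynomials $f$. We call $\delta$ \emph{inner} if there is $\zeta\in L^2(\cM)$ with $\eta_i(X)=X_i\zeta-\zeta X_i$ for all $i$.
\end{defn}

Up to an adjoint, $J$ is the partial conjugate variable $J_\eta(X)$ of \cite{Sh1}. By \eqref{eq:cauchy}, equation \eqref{eq:conj} extends to convergent series. If $f(X)=0$, applying it to $afb$ for all polynomials $a,b$ gives $(\delta f)(X)=0$, as in \cite{MSW}. So $\delta$ is a well-defined derivation $\cA\to\cA_2$, even if $X$ satisfies relations.

We say that $\delta$ is \emph{real} if $\delta(x^*)=\delta(x)^\dagger$. In that case $J=J^*$. In general $x\mapsto\delta(x^*)^\dagger$ is an analytic derivation with conjugate variable $J^*$, so every analytic derivation is a linear combination of two real ones.

\begin{lem}\label{lem:module}
If $\delta$ is analytic and $h\in\cA_2$, then $\delta_h(x)=\delta(x)\#h$ is analytic. For each $y\in\cA$ there is $\Delta y\in\cA$ such that
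\[
\langle\delta x,\delta y\rangle=\langle x,\Delta y\rangle,\qquad x\in\cA,
\]
and the conjugate variable of $\delta_h$ for $h=\delta(y)^*$ is $(\Delta y)^*$. For each $r>2$ there is $C_r$ with $\|\Delta f(X)\|\le C_r\|f\|_r$.
\end{lem}

\begin{proof}
Let $h=c\otimes d$, with $c,d$ monomials. Applying \eqref{eq:conj} to $cxd$ gives $\tau_2(\delta(x)\#h)=\tau(J_hx)$, where
\[
J_h=dJc-d\,(\tau\otimes\id)(\delta c)-(\id\otimes\tau)(\delta d)\,c .
\]
For $r$ close to $2$, this is the value of a series whose $r$-norm is at most a constant times $(1+\deg c+\deg d)r^{\deg c+\deg d}$. Summing over monomials proves the first assertion. The others follow from \eqref{eq:cauchy} and $\langle\delta x,\delta y\rangle=\tau_2(\delta(x)\#\delta(y)^*)$.
\end{proof}

The rest of this section is devoted to the following theorem.

\begin{thm}\label{thm:main}
Let $M=W^*(X)$ be a II$_1$ factor. Assume that $X$ contains a non-amenability set and admits an analytic derivation which is not inner. Then for every finite $F\subset M$ and every $\varepsilon>0$ there is an isomorphism
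\[
\iota:M\longrightarrow M*L(\F_\infty)
\]
such that $\|\iota(x)-x\|_2<\varepsilon$ for all $x\in F$.
\end{thm}

We may assume that the derivation is real.

\subsection{Flows.}

Let $S$ be a standard semicircular variable and $Q=M*W^*(S)$. The map $\zeta\mapsto\zeta\#S$ is an isometry from $L^2(\cM)$ to $L^2(Q)$. Let $\cB\subset Q$ be the algebra of convergent series in $(X,S)$, defined in the same way as $\cA$. The next lemma combines ideas from \cite{Vo2} and \cite{Sh2}.

\begin{lem}\label{lem:flow}
Let $\delta$ be a real analytic derivation with conjugate variable $J$. There is a $*$-derivation $D$ of $\cB$ such that
\[
Dx=\delta(x)\#S\quad(x\in\cA),\qquad DS=-J,\qquad\tau\circ D=0 .
\]
There is a one-parameter group $(\theta_t)$ of automorphisms of $Q$ such that, in $L^2(Q)$,
\[
\theta_t(z)-z=\int_0^t\theta_s(Dz)\,ds,\qquad z\in\cB .
\]
\end{lem}

\begin{proof}
Extend $\delta$ by $\delta(S)=0$. Let $\partial_S$ be the derivation which vanishes on $\cA$ and sends $S$ to $1\otimes1$. For $g$ in the algebra generated by $\cA$ and $S$ we have
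\begin{equation}\label{eq:two}
\tau(Jg)=\tau_2(\delta g),\qquad\tau(Sg)=\tau_2(\partial_Sg).
\end{equation}
Indeed, the first identity holds on $\cA$. If $g$ is an alternating product of centered elements with at least one letter from $\mathbb C[S]$, both sides vanish by freeness. The second identity holds for the same reason.

Define $D$ on formal series, using representatives of $\eta_i$ and $J$. Let $f$ be a monomial in $X$ and $S$. Then $\tau(Df)$ is a sum over the letters of $f$. Apply the second identity in \eqref{eq:two} to the terms in which some $X_i$ has been replaced, and the first to those in which some $S$ has been replaced. Both sums are now indexed by pairs consisting of an occurrence of an $X_i$ and an occurrence of $S$. For such a pair, write $f$ cyclically as $X_i\,p\,S\,p'$, and write $\eta_i=\sum a\otimes b$. The pair contributes $\sum\tau(bp)\tau(p'a)$ to the first sum and its negative to the second. Hence $\tau(Df)=0$. This extends to convergent series by \eqref{eq:cauchy}.

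It follows that $\tau((Df)g)=-\tau(f\,Dg)$. Thus $D$ is well defined on $\cB$. It preserves adjoints because it does so on the generators, and so it is skew-symmetric on $L^2(Q)$.

Choose $R>2$ and $K$ so that the $R$-norms of the series $DX_i$ and $DS$ are at most $K$. Applying \eqref{eq:cauchy} $k$ times, with equally spaced radii, gives
\[
\|D^kf\|_r\le k!\Big(\frac{eK}{r'-r}\Big)^k\|f\|_{r'},\qquad 2<r<r'\le R .
\]
Thus every element of $\cB$ is an analytic vector, and the closure of $D$ generates a unitary group $(\theta_t)$ on $L^2(Q)$ by Nelson's theorem \cite{Ne}. There is $t_0>0$ such that, for $|t|<t_0$ and all polynomials $z$, the series $\theta_t(z)=\sum_k t^kD^kz/k!$ converges in operator norm. On polynomials it is a trace-preserving $*$-homomorphism, by the Leibniz rule and $\tau\circ D=0$. Hence $\theta_t$ restricts to an endomorphism of $Q$ for $|t|<t_0$. By the group law, every $\theta_t$ restricts to an automorphism.
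\end{proof}

For $\zeta,\zeta'\in\cM$ put
\[
\{\zeta,\zeta'\}=(\tau\otimes\id)(\zeta'\#\zeta^{\mathrm t})\in M,
\]
where $(a\otimes b)^{\mathrm t}=b\otimes a$. Thus $\{a\otimes b,c\otimes d\}=\tau(bc)\,ad=E_M(aSb\,cSd)$. The flip is a trace-preserving anti-automorphism of $\cM$, so
\begin{equation}\label{eq:holder}
\|\{\zeta,\zeta'\}\|_2\le\|\zeta\|_p\|\zeta'\|_{p'},\qquad \tfrac1p+\tfrac1{p'}=\tfrac12 .
\end{equation}
Skew-symmetry of $D$ gives $\Delta x=-E_M(D^2x)$. Consequently $\Delta(x^*)=(\Delta x)^*$, and
\begin{equation}\label{eq:leibniz}
\Delta(xy)=\Delta(x)y+x\Delta(y)-2\{\delta x,\delta y\},\qquad x,y\in\cA .
\end{equation}

\subsection{Approximate eigenvectors.}

From now until the end of the section, the hypotheses of Theorem \ref{thm:main} are in force, and $\delta=\partial^\eta$ is real and not inner.

\begin{prop}\label{prop:eigen}
There are a constant $C$, numbers $\lambda_n\to\infty$ and self-adjoint elements $y_n\in\cA$ such that $\|y_n\|_2=1$, $\|y_n\|\le2$, and
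\[
\|\Delta y_n-\lambda_ny_n\|_2=o(\lambda_n),\qquad\|\delta y_n\|_4^2\le C\lambda_n .
\]
\end{prop}

\begin{proof}
Let $u_i=\exp(\ii X_i)$, and let $G\subset\cA$ be the group generated by these unitaries. For $w\in G$ define
\[
\pi(w)\zeta=w\zeta w^*,\qquad b(w)=\delta(w)w^*\in\cM,\qquad c(w)=\Delta(w)w^*\in M .
\]
Note that $\{\pi(w)\zeta,\pi(w)\zeta'\}=w\{\zeta,\zeta'\}w^*$ and $\tau(c(w))=\|b(w)\|_2^2$. The Leibniz rule and \eqref{eq:leibniz} give
\begin{align}
b(ww')&=b(w)+\pi(w)b(w'),\notag\\
c(ww')&=c(w)+wc(w')w^*-2\{b(w),\pi(w)b(w')\}.\label{eq:c}
\end{align}
Fix a symmetric probability measure $\mu$ with support $\{1\}\cup\{u_i^{\pm1}:i\in I\}$ and $\mu(1)\ge1/2$. The operator norms of $b$ and $c$ are bounded on this support, by \eqref{eq:cauchy} and Lemma \ref{lem:module}. Let $s,s_1,s_2,\dots$ be independent with law $\mu$, and put $w_L=s_1\cdots s_L$.

\emph{Step 1: the harmonic part of $b$.} This decomposition is standard for group cocycles; see for instance \cite{EO}. The function $g(x,y)=(e^{\ii x}-e^{\ii y})/(x-y)$ has no zeros on $[-2,2]^2$. So $g_i=g(X_i\otimes1,1\otimes X_i)$ is invertible in $\cM$, and
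\begin{equation}\label{eq:g}
\delta(u_i)=g_i\#\eta_i,\qquad u_i\zeta-\zeta u_i=g_i\#(X_i\zeta-\zeta X_i).
\end{equation}
The element $\Pi=\E(s\otimes s^*)\in\cM$ is positive, and
\[
\langle(1-\Pi)\#\zeta,\zeta\rangle=\tfrac12\E\|s\zeta-\zeta s\|_2^2 .
\]
Since $X$ contains a non-amenability set, \eqref{eq:g} implies $\|\Pi\|<1$. Put
\[
\zeta_0=(\Pi-1)^{-1}\#\E b(s)\in\cM,\qquad\beta(w)=b(w)-\pi(w)\zeta_0+\zeta_0 .
\]
Then $\beta$ is a cocycle with $\E\beta(s)=0$. Moreover $\lambda:=\E\|\beta(s)\|_2^2>0$, since otherwise \eqref{eq:g} would show that $\delta$ is inner.

\emph{Step 2: moments.} The sequence $\beta(w_L)=\sum_{j\le L}\pi(w_{j-1})\beta(s_j)$ is a martingale whose increments have operator norm at most some $K$. In particular $\E\|\beta(w_L)\|_2^2=\lambda L$. Let $f_L=\E\|\beta(w_L)\|_4^4$, and expand $f_{L+1}$ in the last increment. The linear terms have mean zero, so H\"older's inequality gives
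\[
f_{L+1}\le f_L+6K^2f_L^{1/2}+4K^3f_L^{1/4}+K^4\le(f_L^{1/2}+4K^2)^2 .
\]
Since $\|b(w)-\beta(w)\|\le2\|\zeta_0\|$, we conclude that
\begin{equation}\label{eq:moments}
\E\|b(w_L)\|_2^2=\lambda L+o(L),\qquad\E\|b(w_L)\|_4^4=O(L^2).
\end{equation}

\emph{Step 3: a law of large numbers.} We claim that
\begin{equation}\label{eq:lln}
\E\|L^{-1}c(w_L)-\lambda\|_2^2\longrightarrow0 .
\end{equation}
Put $k(w)=\{\beta(w),\pi(w)\zeta_0\}-\{\zeta_0,b(w)\}$. The cocycle identities give
\begin{align*}
k(ww')&-k(w)-wk(w')w^*\\
&=\{\beta(w),\pi(ww')\zeta_0-\pi(w)\zeta_0\}+\{\pi(w)\zeta_0-\zeta_0,\pi(w)b(w')\}\\
&=\{b(w),\pi(w)b(w')\}-\{\beta(w),\pi(w)\beta(w')\}.
\end{align*}
Therefore $\gamma=c+2k$ satisfies \eqref{eq:c} with $\beta$ in place of $b$. Iterating,
\begin{equation}\label{eq:gamma}
\gamma(w_L)=\sum_{j=1}^Lw_{j-1}\gamma(s_j)w_{j-1}^*-2\sum_{j=1}^L\{\beta(w_{j-1}),\pi(w_{j-1})\beta(s_j)\}.
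\end{equation}
By \eqref{eq:holder} and Step 2, $\E\|k(w_L)\|_2^2=O(L)$. So it suffices to study the two sums in \eqref{eq:gamma}.

In the first sum, replacing $\gamma(s_j)$ by $\bar\gamma=\E\gamma(s)$ changes it by a martingale of mean square $O(L)$. The operator $T=\E\Ad s$ is a positive contraction on $L^2(M)$. Its fixed vectors commute with every $u_i$, and hence are scalars, because $M$ is a factor. With $z=\bar\gamma-\tau(\bar\gamma)$ we obtain
\[
\E\Big\|\frac1L\sum_{j=1}^Lw_{j-1}zw_{j-1}^*\Big\|_2^2=\frac1{L^2}\sum_{i,j=1}^L\langle T^{|i-j|}z,z\rangle\longrightarrow0 .
\]
Thus the first sum, divided by $L$, converges in mean square to $\tau(\bar\gamma)$.

The second sum is a martingale. Conjugate its $j$-th term by $w_{j-1}^*$, and use $\pi(w)^{-1}\beta(w)=-\beta(w^{-1})$ and the symmetry of $\mu$. The mean square of this term is then seen to be
\[
\E\|\{\beta(w_{j-1}),\beta(s)\}\|_2^2=\sum_{i<j}\E\|\{\pi(w_{i-1})\beta(s_i),\beta(s)\}\|_2^2 ,
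\]
where the equality follows from orthogonality of martingale increments.

The summands on the right tend to zero as $i\to\infty$. Indeed, for elementary tensors,
\[
\{\pi(w)(a_1\otimes a_2),a_3\otimes a_4\}=\tau(w^*a_3a_2)\,wa_1a_4,
\]
and $\E|\tau(w_i^*x)|^2=\tau_2(\Pi^i\#(x^*\otimes x))\to0$ for $x\in M$. By \eqref{eq:holder} and approximation in $L^4(\cM)$, it follows that $\E\|\{\pi(w_i)\zeta,\zeta'\}\|_2^2\to0$ for all $\zeta,\zeta'\in\cM$. Dominated convergence then handles the random arguments $\beta(s_i)$ and $\beta(s)$. Hence the second sum in \eqref{eq:gamma} has mean square $o(L^2)$.

We have shown that $L^{-1}c(w_L)$ converges in mean square to a scalar. Taking traces and using \eqref{eq:moments}, we see that the scalar is $\lambda$. This proves \eqref{eq:lln}.

\emph{Step 4.} By \eqref{eq:moments}, \eqref{eq:lln} and Markov's inequality, we can choose values $v_n$ of $w_n$ with
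\[
\|\Delta v_n-\lambda nv_n\|_2=o(n),\qquad\|\delta v_n\|_4^2=O(n).
\]
The same estimates hold for $v_n^*$, since $\delta$ is real. Multiplying $v_n$ by $\ii$ if necessary, assume that $\operatorname{Re}\tau(v_n^2)\ge0$, so that $\|v_n+v_n^*\|_2\ge\sqrt2$. Now take $\lambda_n=\lambda n$ and $y_n=(v_n+v_n^*)/\|v_n+v_n^*\|_2$.
\end{proof}

\subsection{Moving a semicircular variable into $M$.}

We use the Fock space description of free products. If $S(f)$, $f\in\mathcal K_{\mathbb R}$, is a semicircular system free from $M$, the $L^2$-space of the algebra that it generates with $M$ is
\begin{equation}\label{eq:fock}
\bigoplus_{k\ge0}L^2(M)\otimes(\mathcal K\otimes L^2(M))^{\otimes k}.
\end{equation}
The conditional expectation associated with a subspace of $\mathcal K_{\mathbb R}$ acts by projecting each copy of $\mathcal K$ onto the complexification of that subspace. In particular $L^2(Q)=\bigoplus_k\cC_k$, where $\cC_0=L^2(M)$ and $\cC_1=L^2(\cM)\#S$. Let $p$ be the projection onto $\cC_0\oplus\cC_1$.

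\begin{lem}\label{lem:weak}
Let $0<\kappa<1$. There are real numbers $a<1$ and $b$ with
\[
b^2\ge2(1-a)(1-\kappa),
\]
automorphisms $\alpha_n$ of $Q$, and self-adjoint elements $y_n\in M$ with $\|y_n\|_2=1$, such that:

\noindent(a) $\|\alpha_n(x)-x\|_2\to0$ for all $x\in M$, and $y_n\to0$ weakly;

\noindent(b) $p\,\alpha_n^{-1}(S)\to aS$ and $p\,\alpha_n^{-1}(y_n)\to bS$ weakly.
\end{lem}

\begin{proof}
Take $y_n$, $\lambda_n$ and $C$ from Proposition \ref{prop:eigen}. For $x\in\cA$ we have $\lambda_n\langle y_n,x\rangle=\langle y_n,\Delta x\rangle+o(\lambda_n)$, so $y_n\to0$ weakly.

Let $h_n=\delta(y_n)^*/\lambda_n$. Then $h_n^\dagger=h_n$, so $\delta_{h_n}$ is a real analytic derivation. Its conjugate variable is $\Delta y_n/\lambda_n$, by Lemma \ref{lem:module}. Let $D_n$ and $\theta^n_t$ be the corresponding derivation and flow from Lemma \ref{lem:flow}. For $x\in\cA$,
\begin{gather*}
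\|D_nx\|_2\le\|\delta x\|\,\|h_n\|_2\to0,\qquad\|D_nS+y_n\|_2\to0,\\
\|D_ny_n\|_2=\|\delta y_n\|_4^2/\lambda_n\le C .
\end{gather*}
Fix a small $t>0$, and put $\alpha_n=\theta^n_t$. The first estimate gives (a). The third gives $\|\theta_s^n(y_n)-y_n\|_2\le Cs$, and so by the second,
\[
\limsup_n\|\alpha_n(S)-S+ty_n\|_2\le Ct^2/2 .
\]

Pass to a subsequence along which $\alpha_n^{-1}(S)\to\xi$ and $\alpha_n^{-1}(y_n)\to\xi'$ weakly. By (a), both limits are orthogonal to $\cC_0$. Put $a=\langle\xi,S\rangle$ and $b=\langle\xi',S\rangle$. Since $y_n\perp S$,
\[
2(1-a)=\lim_n\|\alpha_n(S)-S\|_2^2,\qquad b=\lim_n\langle y_n,\alpha_n(S)-S\rangle .
\]
Thus both $\sqrt{2(1-a)}$ and $|b|$ lie within $Ct^2/2$ of $t$. For small $t$ this gives $a<1$ and the required inequality.

It remains to remove the parts of $p\xi$ and $p\xi'$ that are orthogonal to $S$. For a unitary $u\in M$, let $\rho_u$ be the automorphism of $Q$ which fixes $M$ and sends $S$ to $uSu^*$. Define a unitary operator on $L^2(Q)$ by $V_uz=u\rho_u^{-1}(z)u^*$. It preserves $\cC_0$ and $\cC_1$, and
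\[
V_u(xSx')=(uxu^*)\,S\,(ux'u^*),\qquad x,x'\in M .
\]
Replace $\alpha_n$ by $\rho_u^{-1}\alpha_n\rho_u$ and $y_n$ by $uy_nu^*$. Property (a) is preserved. Since $\alpha_n^{-1}(u)\to u$ and $\|y_n\|\le2$, the two weak limits become $V_u\xi$ and $V_u\xi'$.

As $M$ is a II$_1$ factor, there are unitaries $v_k\in M$ with $\tau(v_kxv_k^*x')\to\tau(x)\tau(x')$ for all $x,x'\in M$ \cite{Po}. The restrictions of $V_{v_k}$ to $\cC_1$ then converge weakly to the projection onto $\mathbb CS$. Hence $pV_{v_k}\xi\to aS$ and $pV_{v_k}\xi'\to bS$ weakly. All the Hilbert spaces are separable, so a diagonal sequence satisfies (a) and (b).
\end{proof}

The inequality for $a$ and $b$ says that nearly all of the displacement of $S$ lies in $M$, although that displacement is small. We now repeat this step many times, using a new auxiliary variable each time so that the errors cannot build up.

\begin{prop}\label{prop:capture}
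Let $P=M*W^*(S_0,S_1,\dots)$, where the $S_j$ are free standard semicircular variables. For every finite $F\subset M$ and every $\varepsilon>0$ there is an automorphism $\alpha$ of $P$ such that
\[
\|\alpha(x)-x\|_2<\varepsilon\quad(x\in F),\qquad\dist_2(\alpha(S_0),M)<\varepsilon .
\]
\end{prop}

\begin{proof}
Fix $\kappa\in(0,1)$ and $T>0$, and apply Lemma \ref{lem:weak}. Let $\sigma>0$ be small, and put
\[
K=\lceil T/\sigma^2\rceil,\qquad\omega=1-\sigma^2(1-a)\in(0,1).
\]
Implied constants below depend only on $a,b,T$. For $1\le j\le K$ let
\[
Z_j=\sigma S_0+\sqrt{1-\sigma^2}\,S_j,\qquad Z_j'=\sqrt{1-\sigma^2}\,S_0-\sigma S_j .
\]
Then $P$ is the free product of $M*W^*(Z_j)$ and $W^*(Z_j',S_k:k\ne0,j)$. Identify the first algebra with $Q$. We shall choose indices $n_1,\dots,n_K$ in turn. Let $\varphi_j$ be the automorphism of $P$ which is $\alpha_{n_j}$ on the first algebra and the identity on the second. Put
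\[
z_j=y_{n_j},\qquad R_0=S_0,\qquad R_j=\varphi_j(R_{j-1}),\qquad r_j=\langle R_j,S_0\rangle .
\]
Each $R_j$ is a self-adjoint element of $P_j=W^*(M,S_0,\dots,S_j)$ with $\|R_j\|_2=1$.

Suppose that $R_{j-1}$ has been defined. By \eqref{eq:fock}, the expectation $E_{P_{j-1}}$ acts on the $k$-th summand of $L^2(M*W^*(Z_j))$ as $\sigma^k$ times the isometry that replaces $Z_j$ by $S_0$. Therefore the summands with $k\ge2$ of a unit vector contribute at most $\sigma^2$ to its inner product with $R_{j-1}$. By Lemma \ref{lem:weak}(b), for all large $n_j$,
\begin{equation}\label{eq:step}
\begin{split}
|\langle R_{j-1},\varphi_j^{-1}(Z_j)\rangle-\sigma a\,r_{j-1}|&\le2\sigma^2,\\
|\langle R_{j-1},\varphi_j^{-1}(z_j)\rangle-\sigma b\,r_{j-1}|&\le2\sigma^2 .
\end{split}
\end{equation}
By Lemma \ref{lem:weak}(a), we can also arrange that $|\langle z_i,z_j\rangle|\le K^{-2}$ for $i<j$, and that
\begin{equation}\label{eq:fix}
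\|\varphi_j(x)-x\|_2\le\sigma^2/K,\qquad x\in F\cup\{z_1,\dots,z_{j-1}\}.
\end{equation}

We have $\varphi_j^{-1}(S_0)=S_0+\sigma(\varphi_j^{-1}(Z_j)-Z_j)$ and $\langle R_{j-1},Z_j\rangle=\sigma r_{j-1}$. So the first estimate in \eqref{eq:step} gives $|r_j-\omega r_{j-1}|\le2\sigma^3$. Since $r_0=1$,
\[
|r_j-\omega^j|\le\frac{2\sigma^3}{1-\omega}=O(\sigma).
\]
The second estimate now gives $\langle R_j,z_j\rangle=\sigma b\,\omega^{j-1}+O(\sigma^2)$. By \eqref{eq:fix}, the automorphism $\varphi_K\cdots\varphi_{j+1}$ moves $z_j$ by at most $\sigma^2$. Hence
\[
\langle R_K,z_j\rangle=\sigma b\,\omega^{j-1}+O(\sigma^2),\qquad1\le j\le K .
\]

Put $m=\sum_{j=1}^K\sigma b\,\omega^{j-1}z_j\in M$. Both $\langle R_K,m\rangle$ and $\|m\|_2^2$ are equal to $\sigma^2b^2\sum_{j=1}^K\omega^{2(j-1)}+O(\sigma)$. Therefore, as $\sigma\to0$,
\[
\|R_K-m\|_2^2\longrightarrow1-\frac{b^2}{2(1-a)}\big(1-e^{-2(1-a)T}\big)\le\kappa+e^{-2(1-a)T}.
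\]
The automorphism $\alpha=\varphi_K\cdots\varphi_1$ sends $S_0$ to $R_K$, and it moves each element of $F$ by at most $\sigma^2$. It suffices to choose $\kappa$ small, then $T$ large, and then $\sigma$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}.}

Let $P=M*L(\F_\infty)$ be as in Proposition \ref{prop:capture}. We first show that, for all finite $F\subset M$ and $F'\subset P$ and every $\varepsilon>0$, there is an automorphism $\alpha$ of $P$ with
\begin{equation}\label{eq:approx}
\|\alpha(x)-x\|_2<\varepsilon\quad(x\in F),\qquad\dist_2(\alpha(z),M)<\varepsilon\quad(z\in F').
\end{equation}
We may assume that $F'$ consists of polynomials in $S_0,\dots,S_N$ with coefficients in $M$, and we add these coefficients to $F$.

Apply Proposition \ref{prop:capture} to $S_0,\dots,S_N$ in turn. At the step for $S_i$, use $S_{N+1},S_{N+2},\dots$ as auxiliary variables, and extend the automorphism by the identity on the other $S_l$ with $l\le N$. Also add to $F$ the elements of $M$ that approximate the images of $S_0,\dots,S_{i-1}$. The composition $\alpha$ moves $F$ arbitrarily little, and makes each $\|\alpha(S_i)-E_M\alpha(S_i)\|_2$ arbitrarily small. Since $\|E_M\alpha(S_i)\|\le2$, this proves \eqref{eq:approx}.

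We finish with the usual approximate intertwining argument. Let $(x_k)$ and $(z_k)$ be $\|\cdot\|_2$-dense sequences in $M$ and $P$, and put $\psi_0=\id$. Given $\psi_{k-1}$, use \eqref{eq:approx} to choose an automorphism $\alpha_k$ of $P$ and elements $m_{k,i}\in M$ with
\[
\|\alpha_k\psi_{k-1}^{-1}(z_i)-m_{k,i}\|_2<2^{-k},\qquad i\le k,
\]
in such a way that $\alpha_k$ moves the elements of $F$, the elements $x_1,\dots,x_k$, and all $m_{l,i}$ with $l<k$ by less than $2^{-k}\varepsilon$. Put $\psi_k=\psi_{k-1}\alpha_k^{-1}$.

Since $\|\psi_k(x)-\psi_{k-1}(x)\|_2=\|\alpha_k(x)-x\|_2$, the maps $\psi_k|_M$ converge pointwise in $\|\cdot\|_2$ to a trace-preserving $*$-homomorphism $\iota:M\to P$. It satisfies $\|\iota(x)-x\|_2<\varepsilon$ for $x\in F$. Moreover $\|\iota(m_{k,i})-z_i\|_2\le2^{-k}(1+\varepsilon)$ for $i\le k$. Thus the von Neumann algebra $\iota(M)$ is $\|\cdot\|_2$-dense in $P$, and $\iota$ is onto. \qed

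\section{Free Decompositions for $q$-Semicircular Variables.}

Let $X=(X_1,\dots,X_n)$, and let $\partial_j$ be the free difference quotient, given by $\partial_jX_k=\delta_{jk}1\otimes1$. Its conjugate variable, when it exists, is Voiculescu's conjugate variable $\xi_j$ \cite{Vo1}. If all the $\xi_j$ lie in $\cA$, the other hypotheses of Theorem \ref{thm:main} are automatic. The verification follows ideas of Dabrowski \cite{Da}.

\begin{thm}\label{thm:conjugate}
Let $n\ge2$. Assume that the conjugate variables of $X_1,\dots,X_n$ exist and are power series in $X$ with radius of convergence greater than $\max_j\|X_j\|$. Then $M=W^*(X)$ is a II$_1$ factor, and $M\cong M*L(\F_\infty)$.
\end{thm}

\begin{proof}
Define $L_j=(\tau\otimes\id)\partial_j$ on $\cA$. By \eqref{eq:conj} its formal adjoint is $L_j^*z=\xi_jz-L_jz$. The Leibniz rule gives
\[
L_j(\xi_jz)=(L_j\xi_j)z+(\tau(\xi_j\,\cdot)\otimes\id)\partial_jz .
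\]
The last term equals $L_j^2z$, by \eqref{eq:conj} and coassociativity of $\partial_j$. Thus $L_jL_j^*z=(L_j\xi_j)z$. Since $L_j\xi_j\in M$, the operator $L_j$ is bounded on $L^2(M)$.

Apply $\tau\otimes\id$ to the identity
\[
z\otimes1-1\otimes z=\sum_j\partial_jz\#(X_j\otimes1-1\otimes X_j).
\]
Writing $P_0$ for the projection onto $\mathbb C1$, and $X_j^r$ for right multiplication by $X_j$, we obtain the first of the relations
\begin{equation}\label{eq:comm}
\sum_j[L_j,X_j]=(n-1)1+P_0,\qquad[L_j,X_j^r]=P_0 .
\end{equation}
The second is immediate from the Leibniz rule.

If $z\in M$ is central, then $\langle[L_j,X_j]z,z\rangle=\langle[L_j,X_j^r]z,z\rangle$. By \eqref{eq:comm}, $(n-1)\|z\|_2^2=(n-1)|\tau(z)|^2$. Hence $M$ is a factor.

Next let $L_j$ act on the first leg of $L^2(\cM)$. It commutes with the right action of $M$, which is on the second leg. So \eqref{eq:comm} gives
\[
(n-1)\|\zeta\|_2^2\le2\sum_j\|L_j\|\,\|\zeta\|_2\,\|X_j\zeta-\zeta X_j\|_2 .
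\]
Thus $X$ is a non-amenability set. In particular $M$ is infinite dimensional.

Finally, the vectors $(X_j\zeta-\zeta X_j)_{j\le n}$ span a right $\cM$-submodule of $L^2(\cM)^n$ whose closure has dimension at most $1$. The $n$ vectors that define $\partial_1,\dots,\partial_n$ generate all of $L^2(\cM)^n$. Hence some $\partial_j$ is not inner, and Theorem \ref{thm:main} applies.
\end{proof}

The same dimension count applies to partial conjugate variables. If the vectors $\eta$ that define analytic derivations span a module of dimension greater than $1$, then one of these derivations is not inner. By \cite{Sh1}, this dimension is a lower bound for $\delta^*(X)$.

Recall that the $q$-semicircular variables are $X_j=\ell_j+\ell_j^*$, where the $\ell_j$ are the creation operators on the $q$-Fock space and satisfy $\ell_i^*\ell_j-q\ell_j\ell_i^*=\delta_{ij}$. Miyagawa and Speicher \cite{MS} proved that, for every finite $n$ and every $q\in(-1,1)$, the conjugate variables of $X_1,\dots,X_n$ exist and are noncommutative power series with infinite radius of convergence. Theorem \ref{thm:conjugate} therefore applies.

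\begin{cor}
Let $-1<q<1$ and $2\le n<\infty$, and let $M_q$ be generated by $n$ $q$-semicircular variables. Then:

\noindent(a) $M_q\cong M_q*L(\F_k)$ for all $1\le k\le\infty$;

\noindent(b) $M_q\cong M_q*B$ for every amenable tracial von Neumann algebra $B$ with separable predual;

\noindent(c) for every $m\ge n$, the factor $M_q$ has $m$ self-adjoint generators with finite free Fisher information, and hence with $\delta^*=m$.
\end{cor}

\begin{proof}
The case $k=\infty$ of (a) is Theorem \ref{thm:conjugate}. The other cases follow from $L(\F_\infty)*L(\F_k)\cong L(\F_\infty)$. Part (b) follows from $L(\F_\infty)*B\cong L(\F_\infty)$ \cite{Dy}. For (c), adjoin $m-n$ free semicircular variables to $X$. The resulting family has conjugate variables \cite{Vo1}, and it generates a copy of $M_q$ by (a). The value of $\delta^*$ is given by the estimate in \cite{Sh1}.
\end{proof}

Theorem \ref{thm:conjugate} also applies directly to free Gibbs laws.

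\begin{cor}
Let $n\ge2$, and let $V$ be any self-adjoint noncommutative polynomial in $n$ variables, with cyclic derivatives $\mathcal D_jV$. If bounded self-adjoint elements $X_1,\dots,X_n$ satisfy
\[
\tau(\mathcal D_jV(X)f(X))=\tau_2((\partial_jf)(X))
\]
for all $j$ and all polynomials $f$, then $W^*(X)\cong W^*(X)*L(\F_\infty)$.
\end{cor}

\section{Free Products and Stallings' Theorem.}

A finitely generated group with infinitely many ends has an unbounded cocycle into its group ring, and by Stallings' theorem it splits over a finite subgroup. For II$_1$ factors we obtain the following counterpart.

\begin{thm}\label{thm:stallings}
For a II$_1$ factor $M$ with separable predual, the following are equivalent:

\noindent(a) $M$ has a generating family which contains a non-amenability set and admits a non-inner analytic derivation;

\noindent(b) $M\cong M*L(\F_\infty)$;

\noindent(c) $M$ is a tracial free product $M_1*M_2$ of diffuse von Neumann algebras.
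\end{thm}

\begin{proof}
Theorem \ref{thm:main} shows that (a) implies (b), and (b) clearly implies (c).

Assume (c), and choose Haar unitaries $u\in M_1$ and $v\in M_2$. Let $X$ be the union of countable, bounded, self-adjoint generating families of $M_1$ and $M_2$ which include the real and imaginary parts of $u$ and $v$. The unitaries $u,v$ generate a free group, and its conjugation representation on $L^2(\cM)$ is a multiple of the regular representation. So $X$ contains a non-amenability set.

Put $\eta_i=X_i\otimes1-1\otimes X_i$ for the generators of $M_1$, and $\eta_i=0$ for those of $M_2$. If $z$ is an alternating product of centered polynomials in the two families, then $\tau_2(\partial^\eta z)$ is a sum of terms $\pm\tau(z')\tau(z'')$, where $z=z'z''$ is a splitting between letters or at an end of the word. These terms vanish by freeness. Thus \eqref{eq:conj} holds with $J=0$. A vector implementing $\partial^\eta$ would commute with $v$, and so would be zero. As $\eta\ne0$, the derivation is not inner.
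\end{proof}

The next statement has the hypotheses of \cite[Corollary 1.4]{DI}, whose conclusion is the absence of Cartan subalgebras.

\begin{cor}
Let $M$ be a II$_1$ factor, and let $M_0\subset M$ be a finitely generated, weakly dense $*$-subalgebra which contains a non-amenability set. Suppose that there is an unbounded derivation $\delta:M_0\to M_0\otimes M_0$ such that $1\otimes1$ is in the domain of $\delta^*$ and $\delta^*(1\otimes1)\in M_0$. Then $M\cong M*L(\F_\infty)$.
\end{cor}

\begin{proof}
Choose finitely many self-adjoint generators of $M_0$, including the real and imaginary parts of the non-amenability set. Then $\delta$ is analytic. It is not inner, because an inner derivation is bounded on the unit ball of $M_0$.
\end{proof}

Two questions are not answered here. First, we do not decide for which $q$ and $n$ the factor $M_q$ is itself a free group factor. Our result shows only that this happens exactly when $M_q*L(\F_\infty)$ is one. Second, we do not know whether finite free Fisher information alone implies free absorption, or whether $L(\Gamma)$ absorbs $L(\F_\infty)$ for every icc group $\Gamma$ with positive first $\ell^2$-Betti number. The essential use of analyticity is in Lemma \ref{lem:flow}, where it allows us to integrate the derivation inside the free product.

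\end{document}
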